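\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Gc}{\mathcal G}
\newcommand{\ff}{\mathbf f}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{\sc Carleson's problem for the Schr\"odinger equation on compact surfaces without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $2/3$ is the optimal Sobolev exponent for almost everywhere convergence of the Schr\"odinger flow to its initial data in the class of smooth compact surfaces without boundary. We first prove an $L^3$ maximal estimate on every such surface, for the fractional Schr\"odinger equation of order $\sigma>1$ with data in $H^s$, $s>\sigma/3$. We then construct, for each $s<2/3$, a smooth surface on which a solution of the Schr\"odinger equation with $H^s$ data diverges on a set of positive measure. This improves the exponent $3/4$ of Wang and Zhang and disproves, in dimension two, their conjecture that $s>1/2$ is always sufficient.
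\end{abstract}

\section{Introduction and main results}
Let $(M,g)$ be a smooth compact Riemannian surface without boundary, $P=-\Delta_g$ and $\Lambda_g=\sqrt P$. We study the equation
\[
i\partial_tu+\Lambda_g^\sigma u=0,\qquad u(0)=u_0\in H^s(M),
\]
with $\sigma>1$, mainly in the Schr\"odinger case $\sigma=2$. Carleson's problem asks for which $s$ one has
\begin{equation}\label{conv}
\lim_{t\to0}e^{it\Lambda_g^\sigma}u_0(x)=u_0(x)\quad\text{for almost every }x,\text{ for all }u_0\in H^s.
\end{equation}

We begin with what is known on $\R^d$ for $\sigma=2$. On the line the condition is $s\ge1/4$ (\cite{Carleson,DK}). Bourgain \cite{Bourgain} proved that $s\geq d/(2(d+1))$ is necessary (see also \cite{LR}). The strict inequality is sufficient by Du-Guth-Li \cite{DGL} for $d=2$ and Du-Zhang \cite{DZ} for $d\ge3$. The planar endpoint $s=1/3$ is treated in the preprint \cite{OAI}, and fractional orders $\sigma>1$ in \cite{ChoKo}.

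On a compact manifold, a wave of frequency $\lambda$ can come back to the same region about $\lambda$ times before $t=1$. Wang-Zhang \cite{WZ} deduced from the Strichartz estimates of Burq-G\'erard-Tzvetkov \cite{BGT} that \eqref{conv} holds on every compact surface when $\sigma=2$ and $s>3/4$. To our knowledge this has remained the best general result. They also proved that $s>1/2$ suffices on round spheres and on $\T^2$, and conjectured that it suffices on every compact manifold. For later work on tori and on the sphere, see \cite{CLS,CGZ,MSSZZ}.

We determine the optimal exponent for surfaces. Here is the positive result.

\begin{theorem}\label{thm upper}
Let $(M,g)$ be a smooth compact surface without boundary, $\sigma>1$ and $s>\sigma/3$. Then
\[
\Big\|\sup_{|t|\le1}|e^{it\Lambda_g^\sigma}u_0|\Big\|_{L^3(M)}\le C\|u_0\|_{H^s(M)},
\]
and \eqref{conv} holds. In particular, $s>2/3$ is sufficient for the Schr\"odinger equation.
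\end{theorem}

The proof starts from the method of Dinh \cite{Dinh}, which extends that of \cite{BGT}. At frequency $h^{-1}$ one replaces $(h\Lambda_g)^\sigma$ by $\psi(h^2P)$ with $\psi\in C_0^\infty$, builds a WKB approximation on time intervals of length $h^{\sigma-1}$, and adds up $h^{1-\sigma}$ such intervals. On each interval we use, in place of the dispersive estimate, a variable coefficient version of the $L^3$ estimate of \cite{DGL}. Its proof follows the scheme of \cite{DGL}. We use the broad-narrow decomposition and polynomial partitioning of \cite{BG,Guth}, the Taylor approximation of curved tubes of \cite{GHI}, and a refined decoupling argument in the spirit of \cite{GIOW,ILX}.

Our second result says that the summation over time intervals cannot be improved.

\begin{theorem}\label{thm lower}
For every $s<2/3$ there exist a smooth compact surface $(M,g)$ without boundary, $u_0\in H^s(M)$ and a sequence $t_j\to0$ such that
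\[
\limsup_{j\to\infty}|e^{-it_j\Delta_g}u_0(x)|=\infty
\]
on a set of positive measure.
\end{theorem}

We shrink Bourgain's example, in the form given in \cite{LR}, to a ball of radius $\lambda^{-1/2}$. We then make it reappear in a new ball after each time step $\lambda^{-1}$. This requires almost $\lambda^2$ quasimodes which look locally like plane waves and whose energies are prescribed modulo $2\pi\lambda$. We obtain them by designing the surface as an optical circuit, which reads the digits of the frequency of a wave by interference and adjusts the length of its path accordingly. Three ideas are borrowed from the theory of computation: the coding of a tape by an area preserving map \cite{Moore}, phase estimation \cite{Kitaev}, and erasing intermediate results by running a computation backwards \cite{Bennett}. No result of these three papers is used.

\begin{rem}
\begin{itemize}
\item[1.] The optimal exponent $2/3$ is twice the Euclidean one.
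\item[2.] The surface in Theorem \ref{thm lower} depends on $s$. We do not decide the endpoint $s=2/3$, nor whether $\sigma/3$ is optimal for $\sigma\in(1,3)\setminus\{2\}$. For $\sigma\ge3$, Theorem \ref{thm upper} follows from the Sobolev embedding.
\end{itemize}
\end{rem}

Section 2 proves Theorem \ref{thm upper} and Section 3 proves Theorem \ref{thm lower}. These sections are independent, and each has its own notation. A computation at a turning point is left to the appendix.

\textbf{Notation.} We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Implicit constants may depend on the small exponents $\eps,\eta$, but a constant $C$ in an exponent is absolute. Unmarked norms are $L^2$ or $\ell^2$ norms. We put $\T=\R/2\pi\Z$, and $\equiv$ is equality modulo $2\pi$.

\section{Maximal estimates on compact surfaces}
\subsection{Reduction of problem}
We recall the WKB approximation of \cite[Theorem 2.7 and Subsection 3.4]{Dinh}.

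\begin{theorem}[Dinh]\label{thm wkb}
Let $\varphi,\psi\in C_0^\infty((0,\infty))$, with $\psi$ real and $\psi(\mu)=\mu^{\sigma/2}$ near $\supp\varphi$. There is $t_0>0$ such that for every $N$, uniformly in $|t|\le t_0$ and $h\in(0,1]$, the operator
\[
e^{ith^{\sigma-1}\Lambda_g^\sigma}\varphi(h^2P)=e^{ith^{-1}\psi(h^2P)}\varphi(h^2P)
\]
is, up to $O(h^N)$ in $\mathcal L(L^2)$, a finite sum of operators given in local coordinates by
\[
u_0\mapsto(2\pi h)^{-2}\int e^{ih^{-1}S(t,x,\xi)}a(t,x,\xi;h)\,\widehat{\chi u_0}(\xi/h)\,d\xi .
\]
Here $\chi$ is a cutoff, $S=x\cdot\xi+t\psi(|\xi|_x^2)+O(t^2)$ is smooth, and $a$ is bounded in $C^\infty$ and supported where $|\xi|_x^2$ lies in a small neighborhood of $\supp\varphi$.
\end{theorem}

The remainder is also $O(h^{-C})$ from $L^2$ to $H^4$. By interpolation, it is bounded from $L^2$ to $L^\infty$ when $N$ is large.

Write $z=(x,t)\in\R^3$. We call \emph{phase of scale} $L\ge1$ a real function on $\R^3\times[-2,2]^2$ of the form
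\begin{equation}\label{phase}
\begin{gathered}
\Phi(z,\xi)=x\cdot\xi+t\phi(\xi)+E(z,\xi),\\
\nabla^2\phi\ge c_0>0,\qquad|\partial^\beta\phi|\le C_\beta,\qquad|\partial_z^\alpha\partial_\xi^\beta E|\le\varepsilon_0C_{\alpha\beta}L^{1-|\alpha|},
\end{gathered}
\end{equation}
where $\varepsilon_0$ is small enough in terms of $c_0$ and finitely many of the other constants. Put $\Tc f(z)=\int e^{i\Phi(z,\xi)}f(\xi)d\xi$. A positive measure $\nu$ on $\R^3$ is \emph{two-dimensional} if every ball of radius $\rho\ge1$ has measure at most $\rho^2$.

\begin{theorem}\label{thm L3}
Let $\Phi$ be a phase of scale $L$ and $\nu$ a two-dimensional measure supported in $B(0,L)$. For all $\eps>0$ and all $f$ supported in $[-1,1]^2$,
\[
\|\Tc f\|_{L^3(\nu)}\le C_\eps L^\eps\|f\|.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm upper}]
Consider one term in Theorem \ref{thm wkb} near a point, which we take as $x=0$. We remove the amplitude by expanding it in a Fourier series in $\xi$, and we cut the frequencies into small squares of fixed size. Near each square, $\phi(\xi)=|\xi|_0^\sigma$ has positive definite Hessian because $\sigma>1$.

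The function $S-x\cdot\xi-t\phi(\xi)$ vanishes to second order at $z=0$. Hence, up to a fixed affine change of variables, $h^{-1}S(ht,hx,\xi)$ agrees for $|z|\le L=\varepsilon_0/h$ with a phase of scale $L$. For any measurable function $t(x)$, the image of $\pi^{-1}dx$ under $x\mapsto(x,t(x))$ is two-dimensional. Also $\|\widehat{\chi u_0}(\cdot/h)\|\lesssim h\|u_0\|$. Theorem \ref{thm L3} and a finite covering of $M$ give, for some $c>0$,
\[
\Big\|\sup_{|t|\le ch^{\sigma-1}}|e^{it\Lambda_g^\sigma}\varphi(h^2P)u_0|\Big\|_{L^3(M)}\lesssim h^{-2}h^{2/3}h^{1-\eps}\|u_0\|=h^{-1/3-\eps}\|u_0\|.
\]
By unitarity this holds on every interval of the same length. Adding the cubes of $O(h^{1-\sigma})$ such estimates gives the bound $h^{-\sigma/3-\eps}\|u_0\|$ for $|t|\le1$. We sum over dyadic $h$; the low frequencies span a finite dimensional space. Finally, \eqref{conv} follows from the maximal estimate by density.
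\end{proof}

\subsection{Wave packets}
Fix a small $\eps>0$ and put $\delta=\eps^2$. Let $B=B(z_0,r)$ with $1\ll r\le L$. A quantity is \emph{negligible} if it is $O(r^{-N})$ for every $N$. Take a real $\chi\in C_0^\infty((-1,1)^2)$ with $\sum_{j\in\Z^2}\chi^2(\cdot-j)=1$. For $T=(\xi_T,y_T)\in r^{-1/2}\Z^2\times r^{1/2}\Z^2$, let
\[
f_T(\xi)=(2\pi)^{-1}r^{1/2}\chi(r^{1/2}(\xi-\xi_T))\,e^{-i\Phi(z_0,\xi)-iy_T\cdot\xi}.
\]
By Fourier series, $f=\sum c_Tf_T$ with $c_T=\langle f,f_T\rangle$ and $\|c\|=\|f\|$. Moreover $\|\sum c_Tf_T\|\le\|c\|$ for every sequence $c$.

The equation $\partial_\xi\Phi(z,\xi_T)=\partial_\xi\Phi(z_0,\xi_T)+y_T$ defines a curve $x=\gamma_T(t)$ with $|\gamma_T^{(j)}|\lesssim L^{1-j}$ for $j\ge1$. Its velocity is $v(z,\xi_T)$, where
\[
v=-(\partial_x\partial_\xi\Phi)^{-1}\partial_t\partial_\xi\Phi .
\]
The map $v(z,\cdot)$ is $C^1$-close to $-\nabla\phi$, hence bi-Lipschitz, and $\partial_zv=O(1/L)$. Let $d_T(z)$ be the distance from $z$ to the curve. Integration by parts gives
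\begin{equation}\label{decay}
|\Tc f_T(z)|\le C_Nr^{-1/2}(1+r^{-1/2}d_T(z))^{-N},\qquad|z-z_0|\lesssim r.
\end{equation}
If $r=L$ and $z_0=0$, this holds on the whole slab $|t|\le L$, where $\partial_\xi^\beta\Phi=O(L)$ for $|\beta|\ge2$. We set
\[
w=r^{1/2+\delta},\qquad W=r^{1/2+2\delta},\qquad\beta=r^{-1/2+3\delta}.
\]

\begin{lem}\label{lem tangent}
Let $u=\sum c_T\Tc f_T$ with $\|c\|\le1$, and let $m(z)=r^{-10}+\sum_{d_T(z)\le W}|c_T|^2$. Let $X\subset B$. Assume that for each $z\in X$ there is a unit vector $\mathbf n\in\R^3$ such that
\[
|\mathbf n\cdot(v(z,\xi_T),1)|\le2\beta\quad\text{whenever }c_T\ne0\text{ and }d_T(z)\le W.
\]
Then $\int_X|u|^6m^{-2}d\nu\lesssim r^{-1+C\eps}$ for every two-dimensional measure $\nu$.
\end{lem}

\begin{proof}
Call a set of frequencies \emph{thin} if, for every $\rho$, its intersection with any square of side $\rho$ lies within $C_0(\rho^2+\beta)$ of a line. If $\xi\mapsto\mathbf n\cdot(v(z,\xi),1)$ is small somewhere, its gradient is bounded below, and its second derivatives are bounded. So the frequencies in the hypothesis form a thin set when $C_0$ is large.

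Let $J=\lfloor1/(2\eps)\rfloor-2$. For $2\le j\le J$ take dyadic numbers $\rho_j\sim r^{-j\eps}$, and $W_j=C_1^{-j}W$ with $C_1$ large. Note that
\begin{equation}\label{scales}
\rho_j^3+\rho_j\beta\lesssim\rho_{j+1}^2,\qquad j<J.
\end{equation}
For a dyadic square $\tau$ of side $\rho_j$, let $u_\tau$ be the part of $u$ with $\xi_T\in\tau$, and put
\begin{gather*}
m_\tau(z)=r^{-10}|\tau|+\sum_{\xi_T\in\tau,\ d_T(z)\le W_j}|c_T|^2,\\
X_\tau=\big\{z\in jB:\ \{\xi_T\in\tau:c_T\ne0,\ d_T(z)\le W_j\}\text{ is thin}\big\}.
\end{gather*}
Let $j<J$, and let $\mu$ be either $\nu$ or Lebesgue measure. We claim that, up to a negligible error,
\begin{equation}\label{step}
\int_{X_\tau}|u_\tau|^6m_\tau^{-2}d\mu\lesssim r^\delta\sum_{\tau'\subset\tau}\int_{X_{\tau'}}|u_{\tau'}|^6m_{\tau'}^{-2}dz,
\end{equation}
where $\tau'$ runs over the squares of side $\rho'=\rho_{j+1}$.

Write $\rho=\rho_j$, let $\xi_\tau$ be the center of $\tau$, and use the bi-Lipschitz coordinates $(y,t)=(\partial_\xi\Phi(z,\xi_\tau),t)$. Then
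\[
\Phi(z,\xi_\tau+\zeta)=\Phi(z,\xi_\tau)+y\cdot\zeta+\Psi(y,t,\zeta),\qquad\partial_{y,t}^\alpha\Psi=O(|\zeta|^2L^{1-|\alpha|}),\quad|\alpha|\ge1.
\]
Tile the $(y,t)$ space by boxes $\Pi$ of size $r^{1/2}\times r^{1/2}\times r^{1/2}/\rho$, and fix one that meets $X_\tau$. For $\xi_T\in\tau$, the function $\partial_\xi\Phi(\cdot,\xi_T)$ varies by $O(r^{1/2})$ on $2\Pi$. Thus a packet with $d_T\le W_{j+1}$ somewhere on $2\Pi$ has $d_T\le W_j$ everywhere on $\Pi$. Call such a packet \emph{relevant}. The other packets are negligible on $2\Pi$. The relevant frequencies form a thin set, so $2\Pi\subset X_{\tau'}$ for all $\tau'\subset\tau$.

Let $\chi_\Pi$ be a bump function equal to $1$ on $\Pi$ and supported in $2\Pi$. Subtract from $\Psi$ its affine part at the center of $\Pi$. After $\Pi$ is rescaled to the unit cube, the remainder has bounded derivatives, since $\rho^2L^{-1}(r^{1/2}/\rho)^2\le1$. So the Fourier transform of $\chi_\Pi e^{i(y\cdot\zeta+\Psi)}$ is negligible in $L^1$ outside a box of size $\beta\times\beta\times\rho\beta$ centered at a point
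\[
\big(\zeta+O(\rho^2),\ q_\Pi(\zeta)+O(\rho^3)\big).
\]
Here $q_\Pi=\frac12\nabla^2\phi(\xi_\tau)+O(\varepsilon_0)$ is a positive definite quadratic form.

The relevant $\zeta$ lie within $O(\rho^2+\beta)$ of a line $\zeta_0+\R e$, with $|e|=1$ and $\zeta_0\perp e$. Project the Fourier space onto the plane spanned by $(e,0)$ and $(0,0,1)$. By \eqref{scales}, the function $\chi_\Pi e^{-i\Phi(\cdot,\xi_\tau)}u_{\tau'}$ has, up to a negligible term, its projected spectrum within $O(\rho'^2)$ of the parabola $s\mapsto(s,q_\Pi(\zeta_0+se))$. This spectrum lies above an interval of length $O(\rho')$, and these intervals have bounded overlap.

For such functions $g_{\tau'}$, the decoupling theorem for the parabola \cite{BD}, with Minkowski's inequality in the third variable, gives $\|\sum g_{\tau'}\|_6^6\lesssim r^\delta(\sum\|g_{\tau'}\|_6^2)^3$. The spectra lie in a fixed ball and $\mu$ is bounded on unit balls, so the $L^6(\mu)$ norm is controlled by the $L^6$ norm. Let $M_{\tau'}$ be $r^{-10}|\tau'|$ plus the sum of $|c_T|^2$ over the relevant packets of $\tau'$. By H\"older's inequality, up to a negligible error,
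\[
\int_\Pi|u_\tau|^6d\mu\lesssim r^\delta\Big(\sum_{\tau'}M_{\tau'}\Big)^2\sum_{\tau'}M_{\tau'}^{-2}\int_{2\Pi}|u_{\tau'}|^6dz.
\]
We have $\sum M_{\tau'}\le m_\tau$ on $\Pi$ and $M_{\tau'}\ge m_{\tau'}$ on $2\Pi$. Summing over $\Pi$ proves \eqref{step}.

For $j=2$ we have $X\subset X_\tau$ and $|u|^6m^{-2}\lesssim r^{C\eps}\sum_\tau|u_\tau|^6m_\tau^{-2}$. For $j=J$, each $\tau$ contains $O(r^{6\eps})$ points $\xi_T$, so \eqref{decay} gives $|u_\tau|^2\lesssim r^{-1+6\eps}m_\tau$. Iterating \eqref{step} and using $J\delta\le\eps$, we get
\[
\int_X|u|^6m^{-2}d\nu\lesssim r^{-3+C\eps}\sum_\tau\int_{JB}m_\tau\,dz+r^{-1}\lesssim r^{-3+C\eps}\,rW^2\lesssim r^{-1+C\eps}.\qedhere
\]
\end{proof}

\subsection{The broad estimate}
A polynomial $Q$ on $\R^3$ is non-singular if $\nabla Q\ne0$ on its zero set $Z(Q)$. We use two results of \cite[Sections 1 and 4]{Guth}.
\begin{itemize}
\item[(G1)] Given $0\le F\in L^1(\R^3)$ and $D\ge1$, there is a product $Q_0$ of non-singular polynomials, of degree at most $D$, such that $\R^3\setminus Z(Q_0)$ is a disjoint union of open sets $O_i$ with $\int_{O_i}F\lesssim D^{-3}\int F$.
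\item[(G2)] Let $Q$ be non-singular of degree $D$, and consider a cylinder of radius $\rho$ and a number $0<a<1/10$. The points of $Z(Q)$ in the cylinder whose tangent plane makes an angle at least $a$ with the axis lie in $O_D(1)$ pieces of the cylinder of length $\rho/a$.
\end{itemize}

Divide $[-1,1]^2$ into $K^2$ equal squares $\theta$. For a family $\ff=(f_\theta)$, put $\|\ff\|^2=\sum\|f_\theta\|^2$ and let $\Tc_A\ff(z)$ be the $A$-th largest of the numbers $|\Tc f_\theta(z)|$, or $0$ if $A>K^2$. Then
\begin{equation}\label{subadd}
\Tc_{A+4}(\ff+\ff')\le\Tc_A\ff+\Tc_5\ff'.
\end{equation}

\begin{prop}\label{prop broad}
Let $k\ge0$, $p=3+\eps$ and $1\le r\le L^{1-\eps}$. Suppose that each $f_\theta$ is supported within $1/((k+2)K)$ of $\theta$. For every ball $B$ of radius $r$, every two-dimensional $\nu$ and every $H>0$,
\[
H^p\,\nu\{z\in B:\Tc_{4k+1}\ff(z)>H\}\le C_{k,K,\eps}\big(r^{2(1-\delta)^k}+r^{C\eps}\big)\|\ff\|^p.
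\]
\end{prop}

\begin{pro}
\end{pro}
\noindent\textit{Proof.} The estimate is trivial if $k=0$ or $r$ is bounded. Assume it for $k-1$, and let $r$ be large. Consider all families $f_\theta=\sum_Tc_{\theta,T}f_T$ with $\xi_T$ within $1/((k+2)K)+2r^{-1/2}$ of $\theta$. They satisfy the support condition for $k-1$. Let $X=\{z\in B:\Tc_{4k+1}\ff>H\}$, and let $\mathcal C$ be the best constant in
\[
H^p\nu(X)\le\mathcal C\|c\|^p
\]
over all these families and all $H$. It is finite, and it is enough to bound it. We normalize $\|c\|=1$. We may assume $r^{-1}\le H\lesssim1$, since otherwise $H^p\nu(X)\le1$.

Let $\tilde\gamma_T$ be the Taylor polynomial of $\gamma_T$ of degree $\lceil1/\eps\rceil$ at the central time of $B$. Since $L\ge r^{1+\eps}$, we have $\gamma_T-\tilde\gamma_T=O(1)$ and $\gamma_T'-\tilde\gamma_T'=O(1/r)$ over the time range of $3B$. Apply (G1) to the convolution of $\nu|_X$ with the indicator function of the unit ball, with a constant $D$ to be chosen.

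\paragraph{Step 1: The cells}
Suppose that half of $\nu(X)$ lies at distance more than $3w$ from $Z(Q_0)$, and let $X_i$ be the part of that set in $O_i$. Let $c^i$ be the restriction of $c$ to the packets with $d_T\le w$ somewhere on $X_i$. For such a packet the graph of $\tilde\gamma_T$ enters $O_i$. This graph enters $O(D)$ cells, so $\sum\|c^i\|^2\lesssim D$. By \eqref{decay} and the definition of $\mathcal C$, we have $(H/2)^p\nu(X_i)\le\mathcal C\|c^i\|^p$. Also $\nu(X_i)\lesssim D^{-3}\nu(X)$. Therefore
\[
\nu(X)\le2\sum_i\nu(X_i)\lesssim(D^{-3}\nu(X))^{1-2/p}(\mathcal CH^{-p})^{2/p}D,
\]
that is, $H^p\nu(X)\lesssim D^{-\eps}\mathcal C$. We fix $D$ so that this gives $H^p\nu(X)\le\mathcal C/2$.

\paragraph{Step 2: Transverse packets}
Otherwise there is a non-singular factor $Q$ of $Q_0$ such that the set $X'$ of points of $X$ within $3w$ of $Z(Q)$ has $\nu(X')\gtrsim\nu(X)$. Cover $B$ by $O(r^{3\delta})$ balls $B'$ of radius $r^{1-\delta}$ with bounded overlap. We say that $T$ is transverse in $B'$ if some $z'\in Z(Q)\cap2B'$ satisfies
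\[
d_T(z')\le2W,\qquad|\nabla Q(z')\cdot(v(z',\xi_T),1)|>\beta|\nabla Q(z')|.
\]
At such a point $v(z',\xi_T)=\tilde\gamma_T'(t')+o(\beta)$. Apply (G2) to the polynomial $Q(x+\tilde\gamma_T(t),t)$ and a cylinder of radius $O(W)$ about the $t$ axis. Since $W/\beta=r^{1-\delta}$, each packet is transverse in $O(1)$ balls.

In each $B'$ write $\ff=\ff'+\ff''$, where $\ff'$ contains the transverse packets. Then $\sum_{B'}\|\ff'\|^p\lesssim1$. By the induction hypothesis, the points where $\Tc_{4k-3}\ff'>H/2$ contribute $O(r^{2(1-\delta)^k}+r^{C\eps})$ to $H^p\nu(X')$.

\paragraph{Step 3: Tangent packets}
At the remaining points of $X'\cap B'$ we have $\Tc_5\ff''>H/2$, by \eqref{subadd}. Among five squares there are two that do not touch. So it is enough to fix two such squares, with corresponding terms $u_1,u_2$ of $\Tc\ff''$ and weights $m_1,m_2$ as in Lemma \ref{lem tangent}, and to estimate the measure of
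\[
X''=\{z\in X'\cap B':|u_1|>H/2,\ m_1\le m_2\}.
\]
Lemma \ref{lem tangent} applies to $u_1$ on $X''$, with $\mathbf n$ normal to $Z(Q)$ at a point within $3w$ of $z$.

The frequencies of $u_1$ and $u_2$ are $1/K$ apart, and $v(z,\xi)=v(z_0,\xi)+O(r^{-\eps})$ on $3B$. Thus the $W$-neighborhoods of two curves, one from each family, meet $B$ in a common set of diameter $O(W)$. This gives $\int_Bm_1m_2\,d\nu\lesssim W^2$. By the Cauchy-Schwarz inequality,
\[
\nu(X'')^2\le\int_{X''}m_1^{-2}d\nu\int_{X''}m_1m_2\,d\nu\lesssim H^{-6}r^{-1+C\eps}W^2.
\]
Hence $H^p\nu(X'')\lesssim H^3\nu(X'')\lesssim r^{C\eps}$, and we may sum over $B'$.

The three steps give $\mathcal C\le\mathcal C/2+O(r^{2(1-\delta)^k}+r^{C\eps})$, which closes the induction.\hfill$\Box$

\begin{proof}[Proof of Theorem \ref{thm L3}]
Choose $k$ with $(1-\delta)^k\le\eps$, put $A=4k+1$, and then choose $K\ge A^{1/\eps}$. We may assume $L$ is large. Divide $[-1,1]^2$ repeatedly into $K^2$ equal squares, and stop at the last generation $j_0$ with $K^{-2j_0}L\ge L^\eps$. For a square $\tau$, let $f_\tau=f1_\tau$, and let $\ff_\tau$ be the family of the $f_{\tau'}$ over the children $\tau'$ of $\tau$. We have
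\[
|\Tc f_\tau|\le A\max_{\tau'}|\Tc f_{\tau'}|+K^2\Tc_A\ff_\tau .
\]
Iterate this inequality, and note that $A^{j_0}\le L^\eps$ and that $\sum\|f_\tau\|^3\le\|f\|^3$ in each generation. It remains to bound by $L^{C\eps}\|f_\tau\|$ the $L^3(\nu)$ norm of $\Tc_A\ff_\tau$ in generations below $j_0$, and that of $\Tc_1\ff_\tau$ in generation $j_0$.

If $\tau=\xi_\tau+[-a,a]^2$, use the variables $\xi=\xi_\tau+a\xi'$ and $z'=(a\partial_\xi\Phi(z,\xi_\tau),a^2t)$. By Taylor's formula in $\xi$, the function $\Phi(z,\xi)-\Phi(z,\xi_\tau)$ becomes a phase of scale $L'=a^2L$, with constants independent of $\tau$. The datum becomes $a^2f_\tau(\xi_\tau+a\,\cdot)$, whose norm is $a\|f_\tau\|$. The preimage of a ball of radius $\rho\ge1$ is covered by $O(1/a)$ balls of radius $\rho/a$. So the image of $\nu$ is $O(a^{-3})$ times a two-dimensional measure on the slab $|t'|\le L'$. The powers of $a$ cancel in the $L^3$ estimate.

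Cut the slab into cubes of side $2L'$. Each wave packet at scale $L'$ is negligible outside $O(1)$ of them, so we only need to treat one cube; the errors are harmless because $L'\ge L^\eps$. Cover the cube by $O(L^{3\eps})$ balls of radius $L'^{1-\eps}$ and normalize the datum. Levels $H\le L'^{-1}$ contribute $O(1)$ to the integral. For each larger dyadic level we apply Proposition \ref{prop broad}, with our $k$ below generation $j_0$, and with $k=0$ in generation $j_0$, where $L'\le K^2L^\eps$. The total loss is $L^{C\eps}$, and $\eps$ is arbitrary.
\end{proof}

\section{Divergence below the exponent $2/3$}
\subsection{Reduction of problem}
In this section $z=(x,y)\in\R^2$. We reduce Theorem \ref{thm lower} to the following statement on quasimodes.

\begin{prop}\label{prop modes}
For each small $\eta>0$ there exist a smooth compact surface $M$ without boundary, a flat open rectangle in $M$ with Euclidean coordinates $z$, and a compact subset $\Yc$ of this rectangle with $|\Yc|>0$, such that the following holds for arbitrarily large $\lambda$. There is a $1$-separated set
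\[
\Xi\subset\{\xi\in\R^2:|\xi-(\lambda,0)|\le\lambda/10,\ \xi_2\le-\lambda^{1-\eta}\},\qquad\#\Xi\ge\lambda^{2-\eta}.
\]
For each $\xi\in\Xi$ there are $E_\xi\in\R$ and $\tilde\xi\in\Z\times\R$ with $|E_\xi-|\xi|^2|\le\lambda^{1+\eta}$, $|\tilde\xi-\xi|\le\lambda^\eta$ and
\begin{equation}\label{congr}
\frac{E_\xi}\lambda\equiv-2\pi\Big(\frac{\tilde\xi_1}H+\frac{\tilde\xi_2}{H^2}\Big)+O(\lambda^{-1+\eta}),\qquad H=\lfloor\lambda^{1/2}\rfloor.
\end{equation}
Finally, for each $z_0\in\Yc$ and $\xi\in\Xi$ there is $\phi_\xi\in H^2(M)$ with
\begin{equation}\label{quasi}
\|\phi_\xi\|+\|(P-E_\xi)\phi_\xi\|\le\lambda^\eta,\qquad|\phi_\xi(z_0+z)-e^{i\xi\cdot z}|\le\tfrac1{10}\quad\text{for }|z|\le\lambda^{-\eta}.
\end{equation}
\end{prop}

\noindent\textit{Proof of Theorem \ref{thm lower}.} Choose a small $\eta$ with $2s+19\eta<4/3$. Below, $c$ is a small absolute constant.

\paragraph{Step 1: Bourgain's example at scale $\lambda^{-1/2}$}
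Put $Q=\lambda^{11/12}$ and
\[
\Omega=\{(\zeta_1,\zeta_2+lQ):|\zeta_1|\le c\lambda^{3/4},\ |\zeta_2|\le c\lambda^{1/2},\ l\in\Z\cap[0,c\lambda^{1/12}]\},\qquad|\Omega|\sim\lambda^{4/3}.
\]
The function $\xi^0\mapsto\#(\Xi\cap(\xi^0+\Omega))$ is $O(|\Omega|)$, is supported in $|\xi^0-(\lambda,0)|\le\lambda/5$, and has integral $|\Omega|\,\#\Xi$. In this disc, the condition
\begin{equation}\label{dioph}
\dist(2j\xi_2^0/Q,\Z)\ge\lambda^{-1/12-2\eta},\qquad1\le j\le\lambda^{1/12},
\end{equation}
fails on a set of measure $O(\lambda^{2-2\eta})$. So there is $\xi^0$ satisfying \eqref{dioph} for which $\Xi'=\Xi\cap(\xi^0+\Omega)$ has $\#\Xi'\gtrsim\lambda^{4/3-\eta}$.

For $1\le j\le c\lambda^{1/3}$ let $s_j=2\pi j/Q^2\le2\pi c\lambda^{-3/2}$, and let $X_j$ be the set where
\[
|x+2s_j\xi_1^0|\le\lambda^{-3/4},\qquad|y|\le\lambda^{-1/2},\qquad\dist\Big(\frac{Q(y+2s_j\xi_2^0)}{2\pi},\Z\Big)<\tfrac12\lambda^{-1/12-2\eta}.
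\]
These sets lie in $[-\lambda^{-1/2},\lambda^{-1/2}]^2$ and have measure $\sim\lambda^{-4/3-2\eta}$. They are disjoint, by \eqref{dioph} if $|j-j'|\le\lambda^{1/12}$ and by the condition on $x$ otherwise. For $z\in X_j$ and $\xi\in\Xi'$ we have
\[
(\xi-\xi^0)\cdot(z+2s_j\xi^0)+s_j|\xi-\xi^0|^2\equiv O(c).
\]
Indeed, $s_jl^2Q^2\equiv0$, $lQ(y+2s_j\xi^0_2)\equiv O(c)$, and every other term is $O(c)$. Thus $\xi\cdot z+s_jE_\xi$ is independent of $\xi\in\Xi'$ modulo $2\pi$, up to $O(c)$.

\paragraph{Step 2: Repetition in time}
Let $J=J_1+J_2H$ with integers $0\le J_1\le\lambda^{-2\eta}H$ and $0\le J_2\le\lambda^{-7\eta}H$, and put $z_J=2\pi(J_1/H,J/H^2)$. Since $\tilde\xi_1\in\Z$, \eqref{congr} gives
\[
JE_\xi/\lambda\equiv-\xi\cdot z_J+O(\lambda^{-\eta}).
\]
The sets $z_J+X_j$ are disjoint. Their union $X$ lies in $B(0,\lambda^{-\eta})$, and $|X|\sim\lambda^{-11\eta}$. The times $J/\lambda+s_j$ form a finite set $T_\lambda\subset(0,t_*]$, where $t_*=O(\lambda^{-7\eta})$. By \eqref{quasi}, for every $z_0\in\Yc$,
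\begin{equation}\label{aligned}
\max_{t\in T_\lambda}\Big|\frac1{\#\Xi'}\sum_{\xi\in\Xi'}e^{itE_\xi}\phi_\xi\Big|\ge\frac12\quad\text{on }z_0+X.
\end{equation}

\paragraph{Step 3: Exact solutions}
Let $\Pi_\xi$ be the spectral projector of $P$ on $[E_\xi-\lambda^{7\eta},E_\xi+\lambda^{7\eta}]$, and put $f_{z_0}=(\#\Xi')^{-1}\sum_{\xi\in\Xi'}\Pi_\xi\phi_\xi$. Integrating the time derivative of $e^{it(P-E_\xi)}\Pi_\xi\phi_\xi$, we get
\[
\Big\|\sup_{0\le t\le t_*}|e^{itP}\Pi_\xi\phi_\xi-e^{itE_\xi}\phi_\xi|\Big\|\le(\lambda^{-7\eta}+t_*)\|(P-E_\xi)\phi_\xi\|\lesssim\lambda^{-6\eta}.
\]
Since $\lambda^{-12\eta}=o(|X|)$, the triangle inequality, Chebyshev's inequality and \eqref{aligned} give
\begin{equation}\label{large}
\max_{t\in T_\lambda}|e^{itP}f_{z_0}|\ge\tfrac14\quad\text{on a set }X(z_0)\subset z_0+X\text{ with }|X(z_0)|\ge|X|/2.
\end{equation}

We next count overlapping spectral windows. Let $\xi,\xi'\in\Xi'$ with $|E_\xi-E_{\xi'}|\le2\lambda^{7\eta}$. Then
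\begin{equation}\label{circle}
(\xi_1-\xi_1')(\xi_1+\xi_1')+(\xi_2-\xi_2')(\xi_2+\xi_2')=O(\lambda^{1+\eta}).
\end{equation}
This gives $|\xi_2-\xi_2'|\lesssim\lambda^{3/4+\eta}\ll Q$. So the two points have the same $l$, and $|\xi_2-\xi_2'|\le2c\lambda^{1/2}$. By \eqref{circle} again, $|\xi_1-\xi_1'|\le c\lambda^{1/2}$. Now \eqref{congr} forces $|\xi_1-\xi_1'|\lesssim\lambda^\eta$, and then \eqref{circle} gives $|\xi_2-\xi_2'|\lesssim\lambda^{2\eta}$. The windows therefore have overlap $O(\lambda^{3\eta})$, and
\[
\|f_{z_0}\|_{H^s}^2\lesssim\lambda^{2s+5\eta}/\#\Xi'\lesssim\lambda^{2s-4/3+6\eta}.
\]

\paragraph{Step 4: Divergence}
We finish with the usual randomization. If $|U|\le|\Yc|/4$, the average of $|U\cap(z_0+X)|$ over $z_0\in\Yc$ is at most $|X|/4$. So we can choose $O(\lambda^{11\eta})$ points $z_0$, one after another, such that the union $U_\lambda$ of the sets $X(z_0)$ has measure at least $|\Yc|/4$.

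Take a lacunary sequence of values of $\lambda$ and let $u_0=\sum_\lambda\sum_{z_0}\pm\lambda^\eta f_{z_0}$, with independent random signs. Then
\[
\mathbb E\|u_0\|_{H^s}^2\lesssim\sum_\lambda\lambda^{2s-4/3+19\eta}<\infty.
\]
With probability at least $1/2$, a sum with independent signs is at least as large in modulus as any given term. So by \eqref{large}, for almost every $z\in U_\lambda$, we have $\max_{t\in T_\lambda}|e^{itP}u_0(z)|\ge\lambda^\eta/4$ with probability at least $1/2$. By Fatou's lemma, this happens for infinitely many $\lambda$ on a set of product measure at least $|\Yc|/8$. Fubini's theorem provides suitable signs, and $\bigcup_\lambda T_\lambda$ can be arranged as a sequence tending to $0$.\hfill$\Box$

\subsection{The WKB approximation in a channel}
The rest of this section proves Proposition \ref{prop modes}. Let $\omega$ be large and $q(p)=\sqrt{1-p^2}$. To an \emph{amplitude} $F\in L^2(\R)$ with compact support in $(-1,1)$ we associate
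\[
\Ec F(x,y)=\Big(\frac\omega{2\pi}\Big)^{\frac12}\int e^{i\omega(q(p)x+py)}\frac{F(p)}{q(p)^{1/2}}\,dp,\qquad\check F(y)=\Big(\frac\omega{2\pi}\Big)^{\frac12}\int e^{i\omega py}F(p)\,dp.
\]
Thus $(\Delta+\omega^2)\Ec F=0$. A function $v$ is \emph{small} on a set if $\|v\|+\omega^{-1}\|\nabla v\|=O(\omega^{-1})$ there. A \emph{box} is a product $I\times Y$ of compact intervals with $I\subset(-1,1)$. It \emph{carries} $F$ if
\[
\supp F\subset I,\qquad\|F\|=O(1),\qquad\|\check F\|_{L^2(\R\setminus Y)}=O(\omega^{-2}).
\]
In that case $\Ec F$ is small on compact sets that avoid the rays $y=y_0+xp/q(p)$ with $(p,y_0)\in I\times Y$. To see this, write $F=\chi F$ with a cutoff $0\le\chi\le1$ supported near $I$, express $F$ through $\check F$, and integrate by parts in $p$.

A \emph{gate} is a unitary operator $U$ of the form
\[
(UF)(\kappa(p))\,\kappa'(p)^{1/2}=e^{i\omega S(p)}F(p),
\]
with $\kappa,S$ smooth and real and $\kappa'>0$. Suppose that $Y'$ is a neighborhood of the set $\{(y-S'(p))/\kappa'(p):(p,y)\in I\times Y\}$. The same integration by parts shows that, for $F$ supported in $I$,
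\begin{equation}\label{egorov}
\|(UF)^\vee\|_{L^2(\R\setminus Y')}\le\|\check F\|_{L^2(\R\setminus Y)}+O(\omega^{-\infty})\|F\|.
\end{equation}

A \emph{room} is a compact polygon with a smooth metric and finitely many \emph{doors}. The doors are open segments in its sides, with disjoint closures. Near each door we are given coordinates $(x,y)$ in which the metric is Euclidean and the door lies in a line $x=\text{const}$. A door is an entrance if $\partial_x$ points inwards, and an exit otherwise.

A \emph{passage} from $F$ at an entrance to $F'$ at an exit is a function $u$ on the room with the following properties:
\begin{itemize}
\item $\|u\|+\|(\Delta_g+\omega^2)u\|=O(1)$;
\item $u-\Ec F$ is small near the entrance, and $u-\Ec F'$ is small near the exit;
\item $u$ is small near the rest of the boundary.
\end{itemize}
All neighborhoods here are independent of $\omega$.

We glue exits to entrances by identifying their coordinates. The interiors of the rooms, together with the doors, then form a smooth Riemannian surface. The commutator of $\Delta_g$ with a cutoff maps small functions to $O(1)$ in $L^2$. Hence we can modify each passage near the boundary so that it equals $\chi_e(y)\Ec F$ or $\chi_e(y)\Ec F'$ near its two doors, and vanishes near the rest of the boundary. Here $\chi_e$ is a fixed cutoff attached to the door $e$. Consecutive passages then match exactly. Adding them up gives the following rule.
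\begin{equation}\label{rule}
\begin{minipage}{0.85\textwidth}
A closed chain of $n$ passages, each starting with the door and amplitude with which the previous one ends, yields $\phi\in H^2$, supported in a fixed compact set, with $\|\phi\|+\|(\Delta_g+\omega^2)\phi\|=O(n)$.
\end{minipage}
\end{equation}
A chain may visit a room many times. We use three kinds of rooms.

\paragraph{Flat rooms}
Let $(x',y')$ be obtained from $(x,y)$ by a rotation of angle $\theta$ and a translation. The substitution $p=\sin\vartheta$ shows that $\Ec F(x,y)=\Ec(UF)(x',y')$, where $U$ is a gate with $\kappa(p)=\sin(\arcsin p-\theta)$. We require $|\arcsin p-\theta|<\pi/2$ on $I$.

Take as the room the intersection of $\{x\ge x_0,\ x'\le x_1'\}$ with a large square. Given a box and one of the numbers $x_0,x_1'$, we can choose the other so that all rays enter through $\{x=x_0\}$ and leave through $\{x'=x_1'\}$. Then $\Ec F$ is a passage, for any doors that contain the crossing points.

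\paragraph{Layered rooms}
On a tall rectangle with $0\le x\le1$, consider the metric
\begin{equation}\label{layer}
a(x)^2dx^2+b(x)^2dy^2 .
\end{equation}
We assume that $a=1$ near both ends, $b=1$ near $0$, and $b$ is a constant $b_1$ near $1$. If $|p|<\min b$ on $I$, put
\begin{equation}\label{wkb}
u=\Big(\frac\omega{2\pi}\Big)^{\frac12}\int e^{i\omega(py+\Sigma(x,p))}\frac{F(p)\,dp}{(b^2-p^2)^{1/4}},\qquad\Sigma(x,p)=\int_0^xa\sqrt{1-p^2/b^2}\,dx'.
\end{equation}
The eikonal and first transport equations hold exactly. So $(\Delta_g+\omega^2)u=O(\|F\|)$ in $L^2$, by Plancherel's theorem in $y$. Moreover $u$ is small away from the rays $y=y_0-\partial_p\Sigma$. With exit coordinates $(x-1,b_1y)$, this is a passage for the gate $\kappa(p)=p/b_1$, $S=\Sigma(1,\cdot)$.

\paragraph{Turning rooms}
These produce an arbitrary phase. The next lemma is proved in the appendix.

\begin{lem}\label{lem turn}
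Let $I\times Y$ and $I\times Y'$ be boxes with $I\subset(1/3,2/3)$, and let $S\in C^\infty(I)$ be real. For every sufficiently large $L$ there is a room with a passage from $F$ to $-ie^{i\omega(L+S)}F$, whenever $F$ is carried by $I\times Y$ and $e^{i\omega S}F$ by $I\times Y'$. Its doors may be any given bounded open intervals containing $Y$ and $Y'$, on the lines $x=0$ of their coordinates.

There is $n_0$ such that, if $G$ is small in $C^{n_0}(I)$, one can replace $S$ by $S+G$ with the same doors and constants. This changes the metric by $O(\|G\|_{C^{n+2}})$ in $C^n$, for each $n$.
\end{lem}

A \emph{channel} is a finite succession of rooms. Suppose that we are given a source box and a target box in $\{|p|\le1/10\}$, each with a door crossed by its rays. Let $U$ be a gate that maps the first $p$ interval onto the second, and whose map $\kappa$ is composed of the rotations and dilations above. Then, for every sufficiently large $L$, there is a channel between these doors which realizes
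\begin{equation}\label{channel}
F\longmapsto-ie^{i\omega L}UF,
\end{equation}
whenever $F$ is carried by the source box and $UF$ by the target box.

To build it, start from the source door with flat and layered rooms that perform $\kappa$ and then increase $\arcsin p$ by $\pi/6$. This brings $p$ into $(1/3,2/3)$. Working backwards from the target door, build a flat room that undoes the last rotation. By \eqref{egorov}, all intermediate amplitudes are carried by fixed boxes. The only thing missing between the two parts is a smooth phase, and Lemma \ref{lem turn} supplies it. The channel may begin with any prescribed layered room, since its phase is corrected in the same way.

\subsection{The surface}\label{sub surface}
Fix a small $\eps>0$, to be taken as a small multiple of $\eta$, and an integer $B\ge20^{1/\eps}$. Put
\[
I=[-\tfrac1{10},\tfrac1{10}],\quad Y=[-20,20],\quad Y^0=[-3,3],\quad Y^-=[-\tfrac14,\tfrac14],\quad Y^+=[\tfrac12,3].
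\]
For integers $|a|\le B/20$, let
\begin{gather*}
\kappa_a(p)=B\sin(\arcsin p-a/B),\qquad I_a=\kappa_a^{-1}(I),\\
y_a=10+100a/B,\qquad Y_a=[y_a-45/B,\,y_a+45/B].
\end{gather*}
The $I_a$ are disjoint subintervals of $I$, on which $B/2\le\kappa_a'\le2B$. The $Y_a$ are disjoint subintervals of $Y\setminus Y^0$.

Let $U_a$ be the gate with map $\kappa_a$ and phase $-y_a\kappa_a$. It moves $y$ to $y_a+y/\kappa_a'$, so \eqref{egorov} holds with the box $I_a\times Y$ and $Y'=Y_a$. Let $U$ be the gate with map $\kappa_0(p)=Bp$ and phase $0$, which moves $y$ to $y/B$. Let $\mathcal A=\{a\in\Z:|a|\le B/20,\ a\ne1\}$.

We take five \emph{stations}. Each is a tall flat rectangle $\{-X^-\le x\le X^+\}$ with $X^\pm>0$, whose doors all use the same coordinates. Entrances are on the left side and exits on the right. We join the stations by the following channels.
\[
\begin{array}{c|c|c|c|l}
\text{stations}&\text{source box}&\text{gate}&\text{target box}&\\ \hline
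1\to2&I\times Y^0&\mathrm{Id}&I\times Y^0&\text{first plate}\\
2\to2&I_a\times Y&U_a&I\times Y_a&a\in\mathcal A\\
2\to3&I_1\times Y&e^{i\omega G(p)}&I_1\times Y&\\
3\to3&I\times Y_a&U_a^{-1}&I_a\times Y&a\in\mathcal A\\
3\to4&I\times Y^0&\mathrm{Id}&I\times Y^0&\text{second plate}\\
4\to1&I_0\times Y^0&U&I\times Y^-&\\
4\to5&I_{-1}\times Y^0&\mathrm{Id}&I_{-1}\times Y^0&\\
5\to5&I\times Y^-&U^{-1}&I_0\times Y^0&\\
5\to1&I\times Y^+&\mathrm{Id}&I\times Y^+&
\end{array}
\]
At each station the source boxes have either disjoint $p$ intervals or disjoint $y$ intervals. We take $X^+$ large in the first case and small in the second. The rays of different boxes then cross the right side in disjoint segments, around which we place the doors. The target boxes and $X^-$ are handled in the same way. We use one value $L\in2\pi\mathbb N$ in \eqref{channel} for all channels.

Each channel marked ``plate'' begins with a layered room with $a=1$ and a fixed nonconstant $b\ge1$, equal to $1$ near both ends. We shall replace the metrics of the first and second plate by
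\begin{equation}\label{plates}
(1+V(x,y))^2dx^2+b(x)^2dy^2,\qquad(1-V(x,y))^2dx^2+b(x)^2dy^2,
\end{equation}
respectively, without adjusting any other room. Initially $V=0$ and $G=0$.

In the glued surface, choose a connected compact subsurface with smooth boundary that contains the compact set of \eqref{rule}. Let $M$ be the double of a slightly larger one, and extend the metric smoothly to $M$. The perturbations caused by $V$ and $G$ are cut off outside the smaller subsurface.

Here is the role of each part. The first plate turns digits of the frequency into the position of very fine interference fringes in $p$. Station 2 magnifies these fringes until the smooth function $G$ can tell them apart. Station 3 and the second plate undo these two operations. The loop through station 4 repeats the process in other parts of the plates, and station 5 restores the initial position.

\subsection{Construction of the quasimodes}
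We construct $V=\sum V_n$ and $G=\sum G_n$ by induction on $n\ge n_0$. Fix disjoint open intervals $J_n\subset I_1$ and points $p_n^*\in J_n$. At stage $n$ the earlier terms are already chosen, and the later ones are set to zero. We let an integer $k$ tend to infinity; constants may depend on $n$ and on the earlier stages.

\paragraph{Step 1: Frequencies and their digits}
Let $r=r_n>r_{n-1}$ be a large integer, independent of $k$, and put
\[
N=\lceil1/\eps\rceil,\quad D=2N,\quad K=\lceil B^{k/r}\rceil,\quad d=K^{-5(D+1)},\quad k'=\lceil2\eps k\rceil.
\]
Consider the words $w\in\mathcal A^k$ with $w_1=\dots=w_{k'}=0$ and $w_{k'+1}=-1$. There are at least $(B/20)^{k-k'-1}$ of them. Set
\[
\kappa_w=\kappa_{w_k}\circ\dots\circ\kappa_{w_1},\qquad p_w=\kappa_w^{-1}(p_n^*),\qquad A_w=\kappa_w'(p_w)\in[(B/2)^k,(2B)^k].
\]
Note that $-p_w\sim B^{-k'}$. The inverse branches $\kappa_a^{-1}$ are contractions, so the chain rule bounds the derivative of $\log(\kappa_w^{-1})'$ on $I$ by a geometric series, uniformly in $w$. Hence
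\begin{equation}\label{distortion}
\kappa_w^{-1}(p')-p_w=A_w^{-1}(p'-p_n^*)\,e^{O(|p'-p_n^*|)},\qquad p'\in I.
\end{equation}

By the pigeonhole principle, there is a set $\mathcal W$ containing a proportion $\gtrsim k^{-1}B^{-4\eps k}$ of the words, on which both $A_w$ and $p_w$ are constant up to a factor $1+B^{-2\eps k}$. Let $A$ be one of these $A_w$, and define
\[
\lambda=Ad^{-4},\qquad m=\lfloor\lambda^\eps\rfloor.
\]
We take $r$ so large that $d^{-10n}\le\lambda^{\eps/2}$ for all large $k$. Then $\lambda=B^{k(1+O(\eps))}$ with an absolute implied constant, and for $w,w'\in\mathcal W$,
\[
\#\mathcal W\ge\lambda^{1-C\eps},\qquad\lambda^{-3\eps}\le-p_w\le\lambda^{-\eps},\qquad\frac{A_w}A,\ \frac{p_w}{p_{w'}}=1+O(\lambda^{-\eps}).
\]
The intervals $\kappa_w^{-1}(I)$ are disjoint, so by \eqref{distortion} the points $p_w$ are $\gtrsim1/A$ apart.

For $w\in\mathcal W$ and $\omega_0\in(\frac\pi{2L}+m\Z)\cap[\lambda,\lambda+\lambda^{1-\eps}]$, put
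\[
\xi=\omega_0(q(p_w),p_w),\qquad\zeta=(\omega_0,\xi_1).
\]
The points $\xi$ are $1$-separated, and there are at least $\lambda^{2-C\eps}$ of them.

Let $e_1\le2r$ be the least integer with $mK^{e_1}\ge4\lambda$. For a given $\xi$ and a uniformly random $\zeta^*\in[0,mK^{e_1}]^2$, the condition
\begin{equation}\label{margin}
\dist\Big(\frac{\zeta_c+\zeta_c^*}{mK^e},\Z\Big)\ge\frac1K,\qquad c=1,2,\quad0\le e\le e_1,
\end{equation}
fails with probability $O(r/K)$. Fix $\zeta^*$ so that it holds for at least half of the $\xi$, and let $\Xi$ be the set of those.

The \emph{label} of $\xi\in\Xi$ is $\nu=\lfloor(\zeta+\zeta^*)/m\rfloor\in\Z^2$. Its \emph{digits} are those of $\nu_1,\nu_2$ in base $K$, and they are indexed by the pairs $(c,e)$. The digit $(c,e)$ is a step function of the angle
\begin{equation}\label{angle}
2\pi\zeta_c/(mK^{e+1})\in\T .
\end{equation}
By \eqref{margin}, it does not change if this angle is moved by less than $2\pi K^{-2}$.

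\paragraph{Step 2: The required delay}
The number $\omega_0$ is an affine function of $\nu_1$. The integer $\tilde\xi_1=m\nu_2-\lfloor\zeta_2^*\rfloor$ equals $\xi_1+O(m)$. Next,
\[
\xi_2=-(\zeta_1-\zeta_2)^{1/2}(\zeta_1+\zeta_2)^{1/2},
\]
and each factor is constant on $\Xi$ up to a factor $1+O(\lambda^{-\eps})$. Replacing $\zeta$ by $m\nu-\zeta^*$ changes this expression by $O(m/|p_w|)$. Taylor's formula therefore gives a polynomial $\tilde\xi_2$ in $\nu$, of degree at most $N$, with $\tilde\xi_2=\xi_2+O(\lambda^{4\eps})$.

Expand $\omega_0^2/\lambda+2\pi(\tilde\xi_1/H+\tilde\xi_2/H^2)$ as a polynomial in the digits, and reduce the value of each of its $O(1)$ monomials to $[0,2\pi)$. We obtain
\[
\Theta\equiv\omega_0^2/\lambda+2\pi(\tilde\xi_1/H+\tilde\xi_2/H^2),\qquad\Theta=O(1),
\]
where $\Theta$ is a sum of bounded functions of at most $N$ digits each.

Let $\Upsilon$ be the Taylor polynomial of degree $N$ of $(\lambda/\omega_0)^2$ in the variable $\omega_0/\lambda-1$. Then $\Upsilon=(\lambda/\omega_0)^2+O(1/\lambda)$. This variable is a sum of a constant and of multiples of single digits, each of size $O(K^2)$. Define
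\begin{gather*}
\Nc=k'+1+\sum_{i=0}^{k'}(2(k-i)+4)=O(\log^2\lambda),\\
\Gc=\frac{\Nc L}{2\lambda}\Theta\Upsilon,\qquad\omega=\frac{\omega_0}{1+\Gc/(\Nc L)},\qquad E_\xi=\omega^2.
\end{gather*}
Then $\omega=\omega_0+O(1)$ and $E_\xi/\lambda=\omega_0^2/\lambda-\Theta+O(1/\lambda)$. This proves \eqref{congr}. Moreover,
\begin{equation}\label{quant}
\Nc(\omega L-\pi/2)+\omega\Gc=\Nc(\omega_0L-\pi/2)\equiv0.
\end{equation}

List all $D$-tuples of digit positions by $0\le i<R=(4r+2)^D$, allowing repetitions. For large $k$ we have $R<k'$ and $R<K/2$. By construction,
\[
\Gc=\sum_{i<R}\Gamma_i,\qquad|\Gamma_i|\le\lambda^{-1/2},
\]
where $\Gamma_i$ depends only on the $D$ digits in the $i$-th tuple. Indeed, each term is $O(\Nc K^{2N}/\lambda)$.

\paragraph{Step 3: The perturbation of the metric}
For $i<R$, define a linear map $\ell^i:\R^2\to\R^{D+1}$ as follows. Its component $0$ is $2\pi(i+1)\zeta_1/(K\lambda)$. Its components $1,\dots,D$ are the forms \eqref{angle} for the $i$-th tuple. Thus $\|\ell^i\|\lesssim1/m$. For $i\ge R$, put $\ell^i=0$ and $\Gamma_i=0$.

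Define a step function of $\vartheta\in\T^{D+1}$ in the following way. If $|\vartheta_0-2\pi(i+1)/K|<\pi/K$ with $0\le i<R$, its value is $\Gamma_i$ at the digits read from $\vartheta_1,\dots,\vartheta_D$. Elsewhere it is $0$. Let $\Gamma$ be its mollification at scale $K^{-3}$. For every $\xi\in\Xi$ and $i\ge0$,
\begin{equation}\label{read}
\Gamma(\vartheta)=\Gamma_i\quad\text{whenever }\dist(\vartheta,\ell^i\zeta)\le K^{-2}\text{ in }\T^{D+1}.
\end{equation}
Let $\mathbf v=(1,K^5,\dots,K^{5D})$. With a fixed $\chi_n\in C_0^\infty(J_n)$ equal to $1$ near $p_n^*$, we set
\[
G_n(p')=\chi_n(p')\,\Gamma\big(d^{-3}(p'-p_n^*)\mathbf v\big).
\]

We now define $V_n$. The functions $b^{-2e}$, $0\le e<N$, are linearly independent on $(0,1)$. So for $i<R$ there is $\mu^i\in C_0^\infty((0,1);\R^2)$, supported in a fixed compact set, with $\int\mu^ib^{-2e}dx=(\delta_{e0},B^{-2ie})$ for $0\le e<N$. This means that
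\[
s^i(p):=\int\mu^i(x)\sqrt{1-B^{2i}p^2/b(x)^2}\,dx=(1,q(p))+O(p^{2N}).
\]
Divide $[1,2]$ into the \emph{lanes} $1+d\,j\cdot\mathbf v+[0,d]$, where $j\in\{0,\dots,K^5-1\}^{D+1}$. Let $\beta_j$ be a cutoff supported in lane $j$ and equal to $1$ at distance at least $d/K$ from its ends, with $\beta_j^{(l)}=O((K/d)^l)$. We set
\[
V_n(x,y)=\sum_{i<R}\sum_j\beta_j(B^iy)\,j\cdot\ell^i\mu^i(x).
\]
By the choice of $r$, as $k\to\infty$,
\begin{equation}\label{smooth}
\|V_n\|_{C^n}\lesssim d^{-2n-1}m^{-1}\to0,\qquad\|G_n\|_{C^{n+2}}\lesssim d^{-4(n+2)}\lambda^{-1/2}\to0.
\end{equation}

We say that $y_0\in[1,2]$ is \emph{good at stage $n$} if it lies in a lane $j^0$ with all components in $[K^4,K^5-K^4)$, at distance at least $4d/K$ from the ends of that lane. The good points form a compact set whose complement has measure $O(D/K)$.

\paragraph{Step 4: A closed chain of passages}
Fix $\xi\in\Xi$, and a point $y_0$ that is good at all stages up to $n$. Take $0\le\chi\in C_0^\infty((-1,1))$ with $\chi\ne0$, and define on $\T^{D+1}$
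\[
c(\vartheta)=\prod_{l=0}^D\chi(K^3\vartheta_l)=\sum_{j\in\Z^{D+1}}c_je^{-\mathrm ij\cdot\vartheta}.
\]
In this step and the next we write $\mathrm i=\sqrt{-1}$. We have $\sum|c_j|=O(1)$ and $c_0\sim K^{-3(D+1)}$. The terms with $|j|_\infty>K^4$ sum to $O(\lambda^{-\infty})$. With $\tau=\omega d(p-p_w)$, let
\[
F(p)=(\omega d/K^2)^{1/2}\chi(K^{-2}\tau)\,c(\tau\mathbf v)\,e^{-\mathrm i\omega py_0}=\sum_jc_jF_j(p).
\]
Each $F_j$ has norm $O(1)$. The function $\check F_j$ is a Schwartz bump of width $d/K^2$, centered at $y_0+d\,j\cdot\mathbf v$. For $|j|_\infty\le K^4$, this center is within $2/K$ of $y_0$ and lies in lane $j^0+j$, at least $4d/K$ from its ends. By \eqref{distortion}, $\kappa_w$ maps $\supp F$ into an $O(K^2d^3)$ neighborhood of $p_n^*$.

We claim that for $0\le i\le k'$ there is a chain of passages from $U^iF$ at station 1 to
\begin{equation}\label{pass}
(-\mathrm ie^{\mathrm i\omega L})^{2(k-i)+3}\,e^{\mathrm i\omega\Gamma_i}\,U^iF
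\end{equation}
at station 4. We follow the amplitude, omitting the factor $-\mathrm ie^{\mathrm i\omega L}$ of each channel.

\emph{The first plate.} Let $i\ge R$. The rays of $U^iF$ start below $y=3B^{-i}$ and go down, since $p<0$. On the other hand $V$ is supported in $y\ge B^{1-R}$. So the solution \eqref{wkb} for the unperturbed plate is $O(\lambda^{-\infty})$, with its derivatives, on $\supp V$, and it is still a passage. In this case put $F^i=F$.

Let $i<R$. The rays of $U^iF_j$ have slope $O(\lambda^{-\eps})=o(d/K)$. For $|j|_\infty\le K^4$, consider the strip
\[
|B^iy-y_0-d\,j\cdot\mathbf v|\le2d/K.
\]
In this strip $V_n$ depends only on $x$. The same is true of the earlier terms of $V$, and they do not depend on $j$. Indeed, $y_0$ is good at the earlier stages, and $1/K$ is much smaller than their margins.

We apply \eqref{wkb} to $U^iF_j$, with $a(x)$ the value of $1+V$ in the strip. Outside the strip, each integration by parts in $p$ gains a factor $K^{-1}$, so the result is $O(\lambda^{-\infty})$ there, with its derivatives. It is therefore a passage for the metric \eqref{plates}. We sum over $j$ with the coefficients $c_j$, and use that $\Sigma$ is linear in $a$. The rest of the channel then delivers $U^iF^i$ to station 2, where
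\begin{equation}\label{shifted}
\begin{gathered}
F^i(p)=e^{\mathrm i\omega\Sigma_i(p)}(\omega d/K^2)^{1/2}\chi(K^{-2}\tau)\,c(\tau\mathbf v-\vartheta^i(p))\,e^{-\mathrm i\omega py_0},\\
\vartheta^i(p)=\omega\,\ell^is^i(p).
\end{gathered}
\end{equation}
Here $\Sigma_i$ collects the contributions of $j^0$ and of the earlier stages. The term $F_j$ has been multiplied by a factor $e^{\mathrm i\omega S(p)}$, with $S$ even and bounded in $C^\infty$ near $0$. Since $S'(p)=O(\lambda^{-\eps})$ on $\supp F$, this term is still concentrated in its strip. On $\supp F$ we have $\omega s^i(p)=\zeta+O(K^2/d)$, and hence
\begin{equation}\label{theta}
\vartheta^i(p)=\ell^i\zeta+O(K^{-3}).
\end{equation}

\emph{Stations 2 and 3.} The amplitude $U^iF^i$ is carried by $I\times Y^0$. Since $\supp F^i\subset\kappa_w^{-1}(I_1)$, it goes through the gates $U_{w_{i+1}},\dots,U_{w_k}$ in turn and ends with support in $I_1$. The errors in \eqref{egorov} add up over these $O(\log\lambda)$ steps, so each amplitude is carried by the required boxes, with uniform constants.

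Let $p\in\supp F^i$, $p'=\kappa_w(p)$ and $\tau'=d^{-3}(p'-p_n^*)$. By \eqref{distortion} and $\lambda=Ad^{-4}$,
\[
\tau'=\tau\big(1+O(\lambda^{-\eps}+K^2d^3)\big).
\]
Since $|\tau|\le K^2$ and $|\mathbf v|\le1/d$, it follows that $|\tau'-\tau||\mathbf v|\le K^{-3}$. By \eqref{shifted}, \eqref{theta} and the support of $c$, we get
\[
\tau'\mathbf v\equiv\ell^i\zeta+O(K^{-3}).
\]
This also holds for $i\ge R$. The earlier terms of $G$ vanish on $J_n$. So by \eqref{read}, $G$ is exactly the constant $\Gamma_i$ on the support of the amplitude, and the channel $2\to3$ multiplies it by $e^{\mathrm i\omega\Gamma_i}$.

At station 3 we apply $U_{w_k}^{-1},\dots,U_{w_{i+1}}^{-1}$. Up to scalar factors, the amplitudes are those already met at station 2, so they are carried by the required boxes. We arrive at $e^{\mathrm i\omega\Gamma_i}U^iF^i$.

\emph{The second plate.} We argue as for the first plate. The terms lie in the same strips and $V$ has the opposite sign, so the phases added by the first plate are removed exactly. This proves \eqref{pass}.

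For $i<k'$, the amplitude $U^iF$ is supported in $I_0$, and the channel $4\to1$ turns it into $U^{i+1}F$. The amplitude $U^{k'}F$ is supported in $I_{-1}$ and goes to station 5. There we apply $U^{-1}$ $k'$ times; this is allowed since $U^iF$ is carried by $I\times Y^-$ for $i\ge1$. We recover $F$, which is carried by $I\times Y^+$ and returns to station 1.

We have used $\Nc$ channels in all. The total scalar factor is $(-\mathrm ie^{\mathrm i\omega L})^\Nc e^{\mathrm i\omega\Gc}$, which is $1$ by \eqref{quant}. The chain is closed, and \eqref{rule} gives $\phi$ with
\[
\|\phi\|+\|(P-E_\xi)\phi\|=O(\log^2\lambda).
\]

\paragraph{Step 5: Conclusion}
Let $z_0=(x_0,y_0)$ be a point of station 1 with $|x_0|\le x_*$, where $x_*>0$ is small and fixed. On $B(z_0,\lambda^{-\eps})$ we have $\phi=c_0\Ec F_0+O(\lambda^{-\infty})$, because the other $F_j$, and the $U^iF$ with $i\ge1$, are concentrated elsewhere. On this ball, the phase $\omega(q(p)x+p(y-y_0))$ in the integral $\Ec F_0$ differs from its value at $p_w$ by $O(K^2d^{-1}\lambda^{-\eps})=o(1)$. Since $\omega=\omega_0+O(1)$, we obtain
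\[
\phi(z)=\gamma\,e^{\mathrm i\xi\cdot(z-z_0)}(1+o(1)),\qquad|\gamma|\sim c_0Kd^{-1/2}\ge d.
\]
Thus, for large $k$, the function $\phi_\xi=\phi/\gamma$ satisfies \eqref{quasi} with $\eps$ in place of $\eta$, uniformly in $\xi$ and $z_0$. This holds for the metric $g_n$ of stage $n$. By elliptic regularity, $\|\phi_\xi\|_{H^2}\le\lambda^3$.

We now fix $k$, and call $\lambda_n$ the resulting value of $\lambda$. By \eqref{smooth} and Lemma \ref{lem turn}, we can take $k$ so large that
\[
\lambda_n\ge2\lambda_{n-1},\qquad\|g_n-g_{n-1}\|_{C^n}+\|V_n\|_{C^n}+\|G_n\|_{C^{n+2}}\le2^{-n}\lambda_{n-1}^{-3},
\]
starting from a large constant $\lambda_{n_0-1}$. We also require that the points which are not good at stage $n$ have measure at most $2^{-n-2}$.

Then $g_n$ converges in $C^\infty$ to a smooth metric $g$, which is still flat on station 1. Replacing $g_n$ by $g$ changes $P\phi_\xi$ by $O(1)$ in $L^2$. Let $\Yc$ be the set of $(x_0,y_0)$ with $|x_0|\le x_*$ and $y_0$ good at every stage. It is compact and has positive measure. All assertions of Proposition \ref{prop modes} now hold for $\lambda=\lambda_n$ and $\eta=C\eps$.\hfill$\Box$

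\appendix
\section{Turning rooms}
We prove Lemma \ref{lem turn}, using the classical inversion of Abel's equation and Langer's approximation (see \cite[Chapter 11]{Olver} for the latter).

Fix a smooth nonincreasing $b$ on $[0,1]$ with $b=1$ near $0$, $b(1)=1/4$, and $b'<0$ wherever $b<1$. We use the metric \eqref{layer}, with $a=1$ near $0$. For any function $a$, put
\[
\Sigma_a(p)=2\int_{b(x)>p}a(x)\sqrt{1-p^2/b(x)^2}\,dx,\qquad p\in I.
\]

\paragraph{Step 1: Prescribing the phase}
Write $S(p)=\tilde S(p^2)$ on $I$, with $\tilde S\in C_0^\infty((1/9,4/9))$ given by a linear extension operator that is bounded on every $C^n$. Set
\[
\mu(\beta)=\frac2\pi\int_0^\infty\tilde S''(\beta+t)\,t^{-1/2}dt,\qquad a_S=\mu(b^2)\,b^2|b'|.
\]
Then $a_S$ is smooth and supported in $\{b\le2/3\}$, and $\|a_S\|_{C^n}\lesssim\|S\|_{C^{n+2}}$. The substitution $\beta=b^2$ and Fubini's theorem give
\[
\Sigma_{a_S}(p)=\int_{p^2}^\infty\mu(\beta)\sqrt{\beta-p^2}\,d\beta=\int_{p^2}^\infty\tilde S''(\beta)(\beta-p^2)\,d\beta=S(p).
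\]

To make the coefficient positive, we add a large piece of a round sphere. The function $|b'|/\sqrt{1-b^2}$ on $\{b<1\}$ has phase
\[
2\int_0^{\arccos p}\sqrt{1-p^2/\cos^2t}\,dt=\pi(1-p).
\]
Cutting this function off very near $\{b=1\}$ changes its phase by an amount that is small in $C^\infty(I)$. We correct this change by the construction above. We obtain a smooth $a_*\ge0$ which vanishes near $0$, is positive on $\{b\le2/3\}$, and has $\Sigma_{a_*}=\pi(1-p)$ on $I$. For large $L$, the function
\[
a=1+a_{S-\Sigma_1}+(L/\pi)a_*
\]
is positive, and $\Sigma_a=S+L(1-p)$. Replacing $S$ by $S+G$ adds $a_G$ to $a$.

\paragraph{Step 2: The passage}
Let $s=\int_0^xa$. The function $p^2/b^2-1$ has exactly one zero, which is simple. So there is a smooth $\zeta(s,p)$ with $\zeta_s>0$ and $\zeta\zeta_s^2=p^2/b^2-1$. Put
\begin{gather*}
v=2\sqrt\pi\,\omega^{1/6}e^{i(\omega\Sigma_a/2-\pi/4)}\,\zeta_s^{-1/2}\operatorname{Ai}(\omega^{2/3}\zeta),\\
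u=\Big(\frac\omega{2\pi}\Big)^{\frac12}b^{-1/2}\int e^{i\omega py}v(s,p)F(p)\,dp.
\end{gather*}
By the Airy equation,
\[
v_{ss}+\omega^2(1-p^2/b^2)v=\zeta_s^{1/2}(\zeta_s^{-1/2})_{ss}\,v.
\]
Also $|v|\lesssim|\zeta|^{-1/4}$, which is square integrable in $s$. Since $b^{1/2}\Delta_gb^{-1/2}$ equals $\partial_s^2+b^{-2}\partial_y^2$ plus a bounded function, Plancherel's theorem gives $\|u\|+\|(\Delta_g+\omega^2)u\|=O(1)$.

Near $x=1$ we have $\zeta>0$, so $u$ is exponentially small. Next, write
\[
\operatorname{Ai}(\omega^{2/3}\zeta)=\frac{\omega^{1/3}}{2\pi}\int e^{i\omega(\zeta t+t^3/3)}dt,
\]
where $t$ can be cut off to a bounded set with error $O(\omega^{-\infty})$. Expressing $F$ through $\check F$ and integrating by parts in $p$ shows that $u$ is small when $|y|$ exceeds a constant. We take the rectangle taller than this.

Near $x=0$, the expansion $\operatorname{Ai}(-t)=\pi^{-1/2}t^{-1/4}\big(\cos(\frac23t^{3/2}-\frac\pi4)+O(t^{-3/2})\big)$ gives
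\[
v=q^{-1/2}\big(e^{i\omega qx}-ie^{i\omega\Sigma_a}e^{-i\omega qx}\big)+O(\omega^{-1}),
\]
with an error $O(1)$ in the $x$ derivative. Hence, up to a small function,
\[
u=\Ec F(x,y)+\Ec\big(-ie^{i\omega(L+S)}F\big)(-x,y-L).
\]
On the side $x=0$, the first term is small away from $Y$ and the second away from $L+Y'$. We put the entrance around $Y$, and the exit around $L+Y'$ with coordinates $(-x,y-L)$. These doors are disjoint when $L$ is large, and $u$ is the required passage. All the estimates involve finitely many derivatives of $a$, which gives the uniformity in $G$.\hfill$\Box$

\begin{thebibliography}{99}
\bibitem{Bennett} {\sc C. H. Bennett}, {\it Logical reversibility of computation}, IBM J. Res. Develop. 17, 525-532 (1973).
\bibitem{Bourgain} {\sc J. Bourgain}, {\it A note on the Schr\"odinger maximal function}, J. Anal. Math. 130, 393-396 (2016).
\bibitem{BD} {\sc J. Bourgain, C. Demeter}, {\it The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182, 351-389 (2015).
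\bibitem{BG} {\sc J. Bourgain, L. Guth}, {\it Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21, 1239-1295 (2011).
\bibitem{BGT} {\sc N. Burq, P. G\'erard, N. Tzvetkov}, {\it Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126, 569-605 (2004).
\bibitem{Carleson} {\sc L. Carleson}, {\it Some analytic problems related to statistical mechanics}, Lecture Notes in Math. 779, Springer, 5-45 (1980).
\bibitem{CGZ} {\sc X. Cen, X. Gao, J. Zhang}, {\it A sharp regularity threshold for Schr\"odinger maximal estimates on standard tori}, arXiv:2609.29047 (2026).
\bibitem{ChoKo} {\sc C. Cho, H. Ko}, {\it Pointwise convergence of the fractional Schr\"odinger equation in $\R^2$}, arXiv:1809.03246 (2018).
\bibitem{CLS} {\sc E. Compaan, R. Luc\`a, G. Staffilani}, {\it Pointwise convergence of the Schr\"odinger flow}, Int. Math. Res. Not. 2021, No. 1, 596-647 (2021).
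\bibitem{DK} {\sc B. Dahlberg, C. Kenig}, {\it A note on the almost everywhere behavior of solutions to the Schr\"odinger equation}, Lecture Notes in Math. 908, Springer (1982).
\bibitem{Dinh} {\sc V. D. Dinh}, {\it Strichartz estimates for the fractional Schr\"odinger and wave equations on compact manifolds without boundary}, J. Differential Equations 263, 8804-8837 (2017), arXiv:1609.07305.
\bibitem{DGL} {\sc X. Du, L. Guth, X. Li}, {\it A sharp Schr\"odinger maximal estimate in $\R^2$}, Ann. of Math. 186, 607-640 (2017).
\bibitem{DZ} {\sc X. Du, R. Zhang}, {\it Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. 189, 837-861 (2019).
\bibitem{Guth} {\sc L. Guth}, {\it A restriction estimate using polynomial partitioning}, J. Amer. Math. Soc. 29, 371-413 (2016), arXiv:1407.1916.
\bibitem{GHI} {\sc L. Guth, J. Hickman, M. Iliopoulou}, {\it Sharp estimates for oscillatory integral operators via polynomial partitioning}, Acta Math. 223, 251-376 (2019).
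\bibitem{GIOW} {\sc L. Guth, A. Iosevich, Y. Ou, H. Wang}, {\it On Falconer's distance set problem in the plane}, Invent. Math. 219, 779-830 (2020).
\bibitem{ILX} {\sc A. Iosevich, B. Liu, Y. Xi}, {\it Microlocal decoupling inequalities and the distance problem on Riemannian manifolds}, Amer. J. Math. 144 (2022).
\bibitem{Kitaev} {\sc A. Kitaev}, {\it Quantum measurements and the Abelian stabilizer problem}, arXiv:quant-ph/9511026 (1995).
\bibitem{LR} {\sc R. Luc\`a, K. Rogers}, {\it A note on pointwise convergence for the Schr\"odinger equation}, Math. Proc. Cambridge Philos. Soc. 166, 209-218 (2019).
\bibitem{MSSZZ} {\sc F. Meng, Y. Song, C. Sun, R. Zhang, J. Zheng}, {\it On the pointwise convergence of NLS flow on $\mathbb S^2$}, arXiv:2604.05851 (2026).
\bibitem{Moore} {\sc C. Moore}, {\it Generalized shifts: unpredictability and undecidability in dynamical systems}, Nonlinearity 4, 199-230 (1991).
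\bibitem{Olver} {\sc F. W. J. Olver}, {\it Asymptotics and special functions}, Academic Press (1974).
\bibitem{OAI} {\sc OpenAI}, {\it Endpoint convergence for the planar Schr\"odinger equation}, preprint, github.com/openai/math (2026).
\bibitem{WZ} {\sc X. Wang, C. Zhang}, {\it Pointwise convergence of solutions to the Schr\"odinger equation on manifolds}, Canad. J. Math. 71, 983-995 (2019), arXiv:1609.02964.
\end{thebibliography}
\end{document}
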